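\documentclass[letterpaper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,times}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{definition}[theorem]{Definition}
\def\eps{{\varepsilon}}
\def\reals{{\mathbb R}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\conv}{conv}

\begin{document}

\title{Nonlinear Tests Help in Polyhedral Decision Problems,\\ but at most Polynomially}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that an algebraic decision tree of bounded degree and depth $T$, deterministic or randomized, that tests membership in a polyhedral set can be replaced by a deterministic linear decision tree of depth $T^{O(1)}$, in any dimension, for all inputs off the boundary of the set. The exponent must be at least $2$. Even for a convex polytope in $\reals^d$, quadratic tests can lower the depth from $\Omega(d\log d)$ to $(1+o(1))d$.
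\end{abstract}

\section{Introduction}

\paragraph{Problem definition and the model.}
Element distinctness, knapsack, $k$-SUM and membership in a polytope are all specified by linear conditions. We ask whether such problems can be solved with fewer tests when the tests may be nonlinear, and how large the saving can be.

\begin{definition}[Polyhedral decision problem]
A set $S\subseteq\reals^d$ is \emph{polyhedral} if it is a finite Boolean combination of halfspaces. The problem is to decide, for a fixed such $S$ and an input $x\in\reals^d$, whether $x\in S$.
\end{definition}

An \emph{algebraic decision tree of degree $\Delta$} is a finite binary tree. Each internal node tests whether $q(x)>0$, for some nonconstant real polynomial $q$ of degree at most $\Delta$, and each leaf is labeled YES or NO. The tree is \emph{linear} if $\Delta=1$. A test may involve any number of variables, and the cost of the tree is its depth. A \emph{randomized} tree is a probability distribution on finitely many trees, and its depth is the largest of their depths.

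A tree \emph{decides} $S$ if it answers correctly on every input outside the zero set of some nonzero polynomial. For a randomized tree we require this with probability at least $2/3$ on each such input. Let $L(S)$ be the least depth of a deterministic linear tree that decides $S$. Logarithms are to base $2$.

The exceptional set is needed for the question to have content. If every input had to be classified, the set $\{0\}$ would take $d$ linear tests and a single quadratic one. The convention does not weaken our separations, because their upper bounds hold on all inputs.

\paragraph{Previous work.}
Rabin~\cite{Rabin} proved that nonlinear tests do not help in recognizing an orthant. Since then, the main lower bounds for linear trees have been extended one at a time to algebraic trees. This was done for the number of connected components~\cite{DL,BenOr}, for topological invariants~\cite{BLY,Yao}, and for the number of faces of a convex polyhedron, when that number is large~\cite{YR,GKV}. Grigoriev et al.~\cite{GKMS} extended bounds of the last kind to randomized trees. These results leave open whether bounded degree and degree one are equally powerful on every polyhedral problem.

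Some savings are known in neighboring models. Snir~\cite{Snir} found a nonconvex problem on which randomized linear trees beat deterministic ones polynomially. Tests of unbounded degree are much stronger. With random bits, a polylogarithmic number of them finds the maximum of $d$ numbers or recognizes the orthant~\cite{TY,GKS}. Without random bits, they locate a point in an arrangement at the information-theoretic cost~\cite{Grig}.

The known limits on such savings depend on the dimension. Point location among $N$ hyperplanes takes a number of linear tests polynomial in $d$ and $\log N$~\cite{MadH84,Meiser,ES}, which turns a tree of bounded degree and depth $T$ into a linear tree of depth $d^{O(1)}T$. The derandomization of Meyer auf der Heide~\cite{MadH85} also loses a factor of $d$. A tree of depth $T$ can depend on $2^T$ or more variables, so these bounds allow an exponential saving. For Boolean decision trees, Nisan~\cite{Nisan} showed that the saving from randomness is polynomial, whatever the number of variables. We know of no analogous theorem for linear trees, and of no earlier full-dimensional polyhedral set on which bounded degree saves more than a constant factor.

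\paragraph{Our results.}
Our main result is that nonlinear tests and random bits together save at most a polynomial.

\begin{theorem}\label{thm:main}
If a polyhedral set $S\subseteq\reals^d$ is decided by a randomized algebraic decision tree of degree $\Delta$ and depth $T$, then $L(S)\le(2\Delta T)^{O(1)}$, independently of $d$. For fixed $\Delta$ and $T\ge2$, the bound is $O(T^{15}\log T)$, and it is $O(T^9\log T)$ if the given tree is deterministic.
\end{theorem}

A polynomial loss is unavoidable, already for deterministic trees.

\begin{theorem}\label{thm:quad}
For arbitrarily large $T$ there is a polyhedral set $S$ that has a deterministic tree of degree $4$ and depth $T$, and for which $L(S)=\Omega(T^2/\log T)$.
\end{theorem}

Nonlinear tests also help in the convex setting of Rabin and of Yao and Rivest~\cite{YR}, and so do random bits.

\begin{theorem}\label{thm:convex}
For every large $d$ there is a full-dimensional convex polytope $P\subset\reals^d$, with $O(d\log^2d)$ facets, such that $L(P)\ge\frac18d\log d-1$. It has a deterministic quadratic tree of depth $(1+o(1))d$, and a randomized linear tree of depth $(2+o(1))d$.
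\end{theorem}

Thus any lower-bound method that also applies to quadratic trees, or to randomized linear trees, underestimates $L(P)$ by a factor of order $\log d$ or more.

The proof of Theorem~\ref{thm:main} follows the pattern of the Nisan--Smolensky argument for Boolean functions (see~\cite{BdW}), which repeatedly queries a maximal family of disjoint monomials of top degree. Here monomials are replaced by the \emph{corners} of $S$, and disjointness by linear independence. Reading the chosen variables is replaced by point location in a quotient space whose dimension depends only on $\Delta$ and $T$.

\section{Preliminaries}\label{sec:prelim}

\paragraph{Regions of linear trees.}
The \emph{region} of a node in a linear tree is the open polyhedron defined by the strict versions of the inequalities on its path. We remove every test that fails to split its region, so that all regions are nonempty. The closure of a region is then defined by the weak inequalities. If the tree decides $S$, a leaf whose closed region contains an interior point of $S$ is labeled YES, and one whose closed region contains an interior point of the complement is labeled NO. In particular, the tree is correct at every point off the boundary of $S$.

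\paragraph{Arrangements and corners.}
Let $f$ be the indicator of $S$, with values taken modulo $2$. Fix a set $H$ of $m$ hyperplanes such that $f$ is constant on each open cell of their arrangement. We may alter $S$ within finitely many hyperplanes, and we do so to make $m$ as small as possible. Let $\Sigma$ be the closed set of points every neighborhood of which meets both a cell with $f=0$ and a cell with $f=1$.

A \emph{flat} is $\reals^d$ or a nonempty intersection of hyperplanes of $H$. For a flat $X$, let $X^\circ$ be $X$ with all the hyperplanes of $H$ that do not contain $X$ removed. Let $N(X)$ be the space of linear forms that are constant on $X$. A \emph{flag of length $c$} is a chain of flats
\[
\reals^d=X_0\supset X_1\supset\cdots\supset X_c,\qquad \dim X_i=d-i .
\]
Along a flag we define locally constant functions $f_i$ on $X_i^\circ$, starting with $f_0=f$. For $p\in X_i^\circ$, a small ball around $p$ in $X_{i-1}$ is cut by $X_i$ into two halves, both contained in $X_{i-1}^\circ$. We let $f_i(p)$ be the sum, modulo $2$, of the values of $f_{i-1}$ on these halves. Iterated jumps of this kind go back to Varchenko and Gelfand~\cite{VG}.

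If $c\ge1$ and $f_c(p)=1$, we call $p$ a \emph{corner of order $c$}, with \emph{carrier} $X_c$. Every corner lies in $\Sigma$, since all the jumps vanish where $f$ is constant.

\begin{observation}\label{obs:const}
Let $c\ge0$, and let $R$ be an open convex set that contains no corner of order $c+1$. Then, for each flag of length $c$, the function $f_c$ is constant on $X_c^\circ\cap R$. In particular, if $X$ carries a corner of order $c\ge1$ that lies in $R$, then $X\cap R\subseteq\Sigma$.
\end{observation}

\noindent{\bf Proof.}
Take two points of $X_c^\circ\cap R$. After moving them slightly, we may assume that the segment joining them avoids all flats of dimension less than $d-c-1$ in $X_c$. Whenever the segment leaves $X_c^\circ$, it crosses a flat $X_{c+1}$ at a point $p\in X_{c+1}^\circ\cap R$. There $f_c$ changes by $f_{c+1}(p)=0$. The last claim follows because $X^\circ$ is dense in $X$ and $\Sigma$ is closed. $\Box$

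\paragraph{Point location.}
We use the following bound of Ezra and Sharir~\cite{ES}, which refines Meiser's method~\cite{Meiser}.

\begin{theorem}[\cite{ES}]\label{thm:pl}
For any $N$ hyperplanes in $\reals^D$, there is a linear decision tree of depth $O(D^2\log(2D)\log(2N))$ in which the region of each leaf misses all $N$ hyperplanes.
\end{theorem}

The tree in~\cite{ES} reports, for every input, whether it lies on one of the hyperplanes, and this implies the stated property of the open regions. Its random samples can be fixed in advance. Any bound polynomial in $D$ and $\log N$ would suffice for the first claim of Theorem~\ref{thm:main}.

\paragraph{Dominant terms.}
Given a tree that decides $S$, let $\mathcal Q$ be the finite set consisting of its tests, the equations of the hyperplanes in $H$, and the polynomial defining the exceptional inputs. A point is \emph{generic} if no member of $\mathcal Q$ vanishes at it.

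A term of a polynomial is \emph{dominant} at a point if its absolute value there exceeds the sum of the absolute values of all the other terms. Given finitely many nonzero polynomials in $c$ variables, take an integer $K\ge2$ above all their degrees, and put
\begin{equation}\label{eq:lac}
\eps_i=\eps^{K^{c+1-i}},\qquad i=1,\ldots,c .
\end{equation}
Distinct monomials become distinct powers of $\eps$. Hence, for small $\eps>0$, each of the polynomials has a dominant term at $(\eps_1,\ldots,\eps_c)$. The use of such points to reduce algebraic trees to Boolean ones is due to~\cite{GKMS,GKS}.

\section{The Algorithm}\label{sec:alg}

\subsection{Algorithm outline}

Call flats $X^1,\ldots,X^k\ne\reals^d$ a \emph{sensitive family} if the sum $N(X^1)+\cdots+N(X^k)$ is direct, and the flats have a common point with a neighborhood $U$ such that $X^i\cap U\subseteq\Sigma$ for all $i$. Let $s$ be the largest size of a sensitive family, and let $\kappa$ be the largest order of a corner. If there are no corners, then $L(S)=0$ by Observation~\ref{obs:const}, so we assume that $\kappa\ge1$.

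The algorithm maintains the region $R$ of the current node, and a space $W$ of linear forms that contains the linear parts of all the tests made so far. Initially $R=\reals^d$ and $W=0$. For $c=\kappa,\kappa-1,\ldots,1$, it performs the following phase.

\begin{description}
\item{(i)} Let $\mathcal X$ be the set of carriers of the corners of order $c$ that lie in $R$.

\item{(ii)} Choose a maximal family $X^1,\ldots,X^k\in\mathcal X$ for which the sum
\[
W'=W+N(X^1)+\cdots+N(X^k)
\]
is direct.

\item{(iii)} For each $X\in\mathcal X$, choose a nonzero form in $N(X)\cap W'$. Let $h_X$ be the level set of this form that contains $X$.

\item{(iv)} Apply Theorem~\ref{thm:pl} to the hyperplanes $h_X$, in the $(\dim W')$-dimensional space whose coordinates are a basis of $W'$. Update $R$, and replace $W$ by $W'$.
\end{description}
After the last phase, the algorithm outputs the value of $f$ on a cell that meets $R$. Only step (iv) accesses the input.

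\paragraph{Algorithm correctness.}
The forms in step (iii) exist by the maximality in step (ii). After step (iv), the region misses every $h_X$, and hence every $X\in\mathcal X$. It therefore contains no corner of order $c$. Since regions only shrink, phase $c$ begins with no corner of order greater than $c$ in $R$. At the end $R$ has no corners at all. By Observation~\ref{obs:const}, applied with $c=0$, the function $f$ has the same value on all the cells that meet $R$.

\paragraph{The dimension of the quotient.}
We claim that $k\le s$ in every phase. Take any $r\in R$, and consider the linear system
\[
w(p)=w(r)\ \text{ for all } w\in W,\qquad p\in X^i\ \text{ for } i=1,\ldots,k .
\]
It has a solution $p$, because the sum in step (ii) is direct. Membership in $R$ depends only on the values of the forms in $W$, so $p\in R$. By Observation~\ref{obs:const}, $X^i\cap R\subseteq\Sigma$ for every $i$. Thus $X^1,\ldots,X^k$ is a sensitive family, as claimed.

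Each phase therefore adds at most $s\kappa$ to $\dim W$, and $\dim W\le s\kappa^2$ throughout. Also $|\mathcal X|\le m^\kappa$. Summing the bound of Theorem~\ref{thm:pl} over the $\kappa$ phases gives
\begin{equation}\label{eq:cost}
L(S)=O\bigl(s^2\kappa^6\log(2s\kappa)\log(2m)\bigr).
\end{equation}

\subsection{Bounding the parameters}

We now assume that $S$ is decided by a tree of degree $\Delta$ and depth $T$, possibly randomized. We use the following fact twice. If $x$ and $x'$ are generic and $f(x)\ne f(x')$, then the tree gives different answers on them with probability at least $1/3$.

\begin{lemma}\label{lem:m}
$m\le3\Delta2^T$.
\end{lemma}

\noindent{\bf Proof.}
Every $h\in H$ carries a corner of order $1$. Otherwise Observation~\ref{obs:const}, applied to the cells of $H\setminus\{h\}$, would let us discard $h$. These corners form a relatively open subset of $h$. We can therefore choose one, $p$, at which the only tests that vanish are those vanishing on all of $h$.

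Take generic points $x,x'$ close to $p$, on opposite sides of $h$. Then $f(x)\ne f(x')$, and each test that does not vanish on $h$ has the same sign at both points. So, with probability at least $1/3$, the tree contains a test vanishing on $h$. A deterministic tree has fewer than $2^T$ tests, and each vanishes on at most $\Delta$ hyperplanes. Summing over $h$ gives $m/3\le\Delta2^T$. $\Box$

\begin{lemma}\label{lem:kappa}
$\kappa\le9\Delta^2T^2$. If the tree is deterministic, then $\kappa\le T$.
\end{lemma}

\noindent{\bf Proof.}
Let $p$ be a corner of order $c$, with flag $X_0\supset\cdots\supset X_c$. Choose vectors $u_i$ parallel to $X_{i-1}$ but not to $X_i$. The map $(p,t)\mapsto p+\sum_it_iu_i$ is an affine bijection from $X_c\times\reals^c$ to $\reals^d$. After moving $p$ slightly within $X_c^\circ$, we may thus assume that $q(p+\sum_it_iu_i)$ is a nonzero polynomial in $t$ for every $q\in\mathcal Q$.

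Take $\eps_i$ as in (\ref{eq:lac}) for these polynomials, and put
\[
x_\sigma=p+\sum_{i=1}^c\sigma_i\eps_iu_i,\qquad g(\sigma)=f(x_\sigma),\qquad \sigma\in\{-1,1\}^c .
\]
For small $\eps$ we have $\eps_1\ll\cdots\ll\eps_c\ll1$. The point $p+\sum_{j>i}\sigma_j\eps_ju_j$ then lies in $X_i^\circ$, and adding $\pm\eps_iu_i$ moves it into the two adjacent cells of $X_{i-1}$. Unfolding the definition of $f_c$ gives $\sum_\sigma g(\sigma)\equiv f_c(p)\equiv1\pmod2$. So $g$ takes the value $1$ an odd number of times.

Each $x_\sigma$ is generic. The sign of a test at $x_\sigma$ is that of its dominant term, which is a fixed sign times a product of at most $\Delta$ of the $\sigma_i$.

Suppose that the tree is deterministic. The vectors $\sigma$ that reach a given leaf are the solutions of at most $T$ affine equations over $\mathbb F_2$. If $T<c$, their number is even for every leaf, which is a contradiction.

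In general, $g$ has a bounded-error query algorithm that reads at most $\Delta T$ bits. On any input, each sensitive bit must be read with probability at least $1/3$, so the sensitivity of $g$ is at most $3\Delta T$. A Boolean function of $c$ bits with an odd number of ones has real degree $c$. By Huang's theorem~\cite{Huang}, the real degree of a Boolean function is at most the square of its sensitivity. Hence $c\le9\Delta^2T^2$. $\Box$

\begin{lemma}\label{lem:s}
$s\le3\Delta T$.
\end{lemma}

\noindent{\bf Proof.}
Let $X^1,\ldots,X^k$ be a sensitive family. Choose affine coordinates $(y_1,\ldots,y_k,z)$, in which the $y_i$ and $z$ are blocks of variables, such that the common point is the origin and $X^i=\{y_i=0\}$. We may take $U$ to be a box centered at the origin. Fix a generic point $(a_1,\ldots,a_k,b)\in U$, and put
\[
x(\lambda)=(\lambda_1a_1,\ldots,\lambda_ka_k,b).
\]
For each $q\in\mathcal Q$, the polynomial $q(x(\lambda))$ is nonzero. Choose $\lambda\in(0,1)^k$ at which all these polynomials have dominant terms, and let $x=x(\lambda)$. This point is generic. Say that a test \emph{uses} $i$ if its dominant term involves $\lambda_i$. A test uses at most $\Delta$ indices.

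Fix $i$, and let $x^i$ be obtained from $x$ by setting $\lambda_i=0$. A test that does not use $i$ keeps its dominant term, so it has the same nonzero sign at $x^i$ as at $x$. Since $x^i\in X^i\cap U\subseteq\Sigma$, there are generic points $x'$ arbitrarily close to $x^i$ with $f(x')\ne f(x)$. For $x'$ close enough, all the tests that do not use $i$ have the same sign at $x'$ as at $x$.

Therefore, with probability at least $1/3$, the path of $x$ contains a test that uses $i$. A path uses at most $\Delta T$ indices, and summing over $i$ gives $k/3\le\Delta T$. $\Box$

\paragraph{The query complexity.}
Substituting Lemmas~\ref{lem:m}--\ref{lem:s} into (\ref{eq:cost}) gives a bound polynomial in $\Delta$ and $T$. For fixed $\Delta$ we have $s=O(T)$ and $\log(2m)=O(T)$. The bound is then $O(T^9\log T)$ when $\kappa\le T$, and $O(T^{15}\log T)$ when $\kappa=O(T^2)$. This proves Theorem~\ref{thm:main}. $\Box$

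\medskip
\noindent{\bf Remark:}
A polynomial dependence on $\Delta$ is necessary. The set $\{x_1x_2\cdots x_d>0\}$ is decided by one test of degree $d$. Its origin is a corner of order $d$ for the flag of coordinate subspaces only when $d=1$, but the coordinate hyperplanes form a sensitive family of size $d$. Lemma~\ref{lem:s} therefore gives $L\ge d/3$ for this set.

\section{The Separations}\label{sec:sep}

\subsection{A nearly quadratic gap}

We use a variant of the pointer function of G\"o\"os, Pitassi and Watson~\cite{GPW}. Each symbol is stored redundantly, so that an adversary can neutralize linear tests. This is the ``stifling'' idea of~\cite{CMSS,BK}, where it is used against parity tests. The new point is that a single quartic test can still check a whole column of symbols.

\paragraph{The set.}
For an integer $k\ge2$, put
\[
h=k\lceil\log k\rceil,\quad n=kh,\quad \Lambda=h^k,\quad M=2^{n+4}n\Lambda,\quad \delta=\frac1{3M\sqrt h}.
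\]
A triple of reals \emph{encodes} an integer $a$ if two of its entries lie in $[a-\delta,a+\delta]$ and the third lies in $[-M,M]$. Its median is then within $\delta$ of $a$, so a triple encodes at most one integer.

The input $x\in\reals^{6n}$ is a table with $k$ columns of $h$ entries each. Entry $(i,b)$, in column $i$ and row $b$, holds two triples, called its \emph{mark} and its \emph{label}. Identify $\{1,\ldots,\Lambda\}$ with $\{1,\ldots,h\}^k$. We put $x$ in $S$ if there are $i$, $b$ and $\lambda\in\{1,\ldots,h\}^k$ such that:
\begin{description}
\item{(a)} All marks in column $i$ encode $0$.
\item{(b)} The label of $(i,b)$ encodes $\lambda$, and the other labels in column $i$ encode $0$.
\item{(c)} For each $j\ne i$, the mark of $(j,\lambda_j)$ encodes $1$.
\end{description}
The set $S$ is a finite union of full-dimensional, possibly unbounded, boxes.

\paragraph{The quartic tree.}
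Let $\varphi(u,v,w)=u^2v^2+v^2w^2+w^2u^2$. On a triple encoding $0$ we have $\varphi\le3\delta^2M^2=1/(3h)$. On a triple encoding $1$ we have $\varphi\ge(1-\delta)^4>1/2$. For each column, test whether the sum of $\varphi$ over its marks exceeds $1/2$. If (a)--(c) hold, then column $i$ is the only one for which it does not, because $\varphi$ is nonnegative.

In that column, find the unique label whose median exceeds $1/2$, and determine $\lambda$ by binary search on this median. Then check (a)--(c) with $O(h+k)$ linear tests. Answer NO if any step fails. This tree is correct on all inputs, and its depth is $O(k+h+\log\Lambda)=O(k\log k)$.

\paragraph{The adversary.}
Suppose that a linear tree of depth less than $n$ decides $S$. We walk down the tree, and maintain a set of \emph{fixed} entries, the others being \emph{free}. We also maintain an affine subspace $E$, parametrized by the coordinates of the free entries, that lies in the closure of the current region. Initially all entries are free and $E=\reals^{6n}$.

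Let $\ell$ be the next test. On $E$ we can write $\ell=\gamma+\sum_\xi c_\xi x_\xi$, summing over the free coordinates. If some $c_\xi$ is nonzero, choose as \emph{pivot} a coordinate with largest $|c_\xi|$, and fix the entry that contains it. This entry is assigned label $0$. It is assigned mark $1$ if it was the last free entry of its column, and mark $0$ otherwise. Set its five non-pivot coordinates to the assigned values, and determine the pivot by the equation $\sum_\xi c_\xi x_\xi=0$.

In either case $\ell$ is now constant on $E$, and we follow a branch whose closed halfspace contains $E$. When we reach a leaf, only $r<n$ entries have been fixed.

Assign any integers in $[0,\Lambda]$ to the free marks and labels, each repeated three times. This determines a point of $E$, and we claim that all its coordinates are less than $M$ in absolute value. Let $\sigma_j$ be the sum of the absolute values of the coordinates that were free after $j$ entries had been fixed. Then $\sigma_r\le6n\Lambda$. By the choice of the pivot, the $j$th pivot has absolute value at most $\sigma_j+5$, so $\sigma_{j-1}\le2(\sigma_j+5)$. Hence
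\[
\sigma_0+10\le2^r(\sigma_r+10)<M .
\]
Consequently, throughout a neighborhood of this point, every triple encodes the integer assigned to it.

We complete the table in two ways. First, give mark $1$ and label $0$ to all free entries. Every column then has a mark $1$, so we obtain an interior point of the complement of $S$.

Second, choose a free entry $(i,b)$. Give mark $0$ to the free entries of column $i$, and mark $1$ to all other free entries. All marks in column $i$ are then $0$, and every column $j\ne i$ has a mark $1$, say in row $\lambda_j$. Put $\lambda_i=1$. Give label $\lambda$ to $(i,b)$ and label $0$ to the other free entries. We obtain an interior point of $S$.

Both points lie in the closed region of one leaf, which is impossible. Thus $L(S)\ge n=\Omega(k^2\log k)$, and Theorem~\ref{thm:quad} follows. $\Box$

\subsection{A convex polytope}

Let $d$ be large, and put $C=[-1,1]^d$, $\theta=d^{7/4}$, $\mu=d\lceil\log^2d\rceil$ and $\ell=\lfloor d\log d\rfloor$. Draw $g_1,\ldots,g_\mu$ independently and uniformly from $\{-d,\ldots,d\}^d$, and let
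\[
P=\{x\in C:\ |\langle g_i,x\rangle|\le\theta\ \text{ for all } i\}.
\]
By Hoeffding's inequality, a uniform point of $C$ violates a given constraint with probability at most $2e^{-\sqrt d/2}$. So $\vol P\ge2^{d-1}$ for every choice of the $g_i$.

The lower bound comes from showing that all polytopes with few facets inside $P$ are small. Volume arguments for convex partitions appear in~\cite{Chazelle,BLY}. Our union bound is modeled on Gluskin's argument for random polytopes~\cite{Gluskin}.

\begin{lemma}\label{lem:random}
With probability tending to $1$, both of the following hold.
\begin{description}
\item{(a)} $\sum_i\langle g_i,x\rangle^2\le4\mu d^3$ for all $x\in C$.
\item{(b)} Every set $Q\subseteq P$ of the form $\{x:|\langle a_j,x\rangle|\le1,\ j=1,\ldots,\ell\}$ has volume at most $d^{-d/8}$.
\end{description}
\end{lemma}

\noindent{\bf Proof.}
(a) By convexity it suffices to consider the $2^d$ vertices of $C$. For a vertex $x$, the variable $Z=\langle g_i,x\rangle$ satisfies $\mathbb Ee^{tZ}\le e^{t^2d^3/2}$ for all $t$. Averaging over a Gaussian $t$ gives $\mathbb Ee^{Z^2/(4d^3)}\le\sqrt2$. By Markov's inequality, (a) fails with probability at most $2^d(\sqrt2/e)^\mu=o(1)$.

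(b) Call $K=\conv(\pm b_1,\ldots,\pm b_\ell)$ \emph{thin} if all $b_j\in\mathbb Z^d$, $C\subseteq K$, and $\vol K\le d^{8d/9}$.

We first show that a violation of (b) yields a thin polytope containing all the $g_i$. Suppose that $\vol Q>d^{-d/8}$, and let $K_0=\theta\conv(\pm a_1,\ldots,\pm a_\ell)$. By polarity, $Q\subseteq P$ implies that $K_0$ contains every $g_i$ and every vector $\pm\theta e_r$. As $\theta\ge d$, it contains $C$.

Let $\beta$ be the largest absolute determinant of $d$ of the $a_j$. Then $Q$ lies in a parallelepiped of volume $2^d/\beta$, so $\beta\le2^dd^{d/8}$. By Carath\'eodory's theorem, $K_0$ is covered by the cross-polytopes spanned by $d$ of the pairs $\pm\theta a_j$. Hence
\[
\vol K_0\le\binom{\ell}{d}\frac{(2\theta)^d\beta}{d!}\le\bigl(4e^2d^{7/8}\log d\bigr)^d .
\]
Round each $2\theta a_j$ to a nearest integer vector $b_j$, and let $K=\conv(\pm b_j)$. The rounding errors lie in $\frac12C\subseteq\frac12K_0$. Comparing support functions gives $K_0\subseteq K\subseteq3K_0$. For large $d$, then, $K$ is thin and contains all the $g_i$.

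Now fix a thin $K$. The unit cubes centered at its integer points lie in $2K$, so there are at most $2^dd^{8d/9}$ such points. The probability that $K$ contains all the $g_i$ is therefore at most
\[
\bigl(d^{-d/9}\bigr)^\mu=2^{-\Omega(d^2\log^3d)} .
\]

It remains to count thin polytopes. Any $d$ vectors in a thin $K$ have absolute determinant at most $d!\vol K\le B$, where $B=d^{2d}$. Let $\beta_j$ be the largest absolute determinant of $d$ vectors among $e_1,\ldots,e_d,b_1,\ldots,b_j$. These are integers with $1=\beta_0\le\beta_1\le\cdots\le\beta_\ell\le B$, so there are at most $B^\ell$ possible sequences. Fix one, and put $\rho_j=\beta_j/\beta_{j-1}$.

Given $b_1,\ldots,b_{j-1}$, take a basis attaining $\beta_{j-1}$. By Cramer's rule, the coordinates of $b_j$ in this basis are at most $\rho_j$ in absolute value. The basis generates a sublattice of index $\beta_{j-1}\le B$ in $\mathbb Z^d$, and each coset has at most $(2\rho_j+1)^d$ points with such coordinates. So there are at most $(3\rho_j)^dB$ choices for $b_j$. Since $\prod_j\rho_j\le B$, the number of thin polytopes is at most
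\[
B^{2\ell+d}\,3^{d\ell}=2^{O(d^2\log^2d)} .
\]
A union bound completes the proof. $\Box$

\medskip
Fix vectors $g_i$ that satisfy (a) and (b).

\paragraph{The lower bound.}
Let a linear tree of depth $L$ decide $P$. We may assume that $L\le\ell$. The regions of its YES leaves lie in $P$ and cover it up to measure zero. So the closure $Q_0$ of one of them has volume at least $2^{d-1-L}$. We have
\[
\int\vol\bigl(Q_0\cap(2c-Q_0)\bigr)\,dc=2^{-d}(\vol Q_0)^2,
\]
and the integrand vanishes for $c\notin Q_0$. Hence, for some $c$, the set $Q=(Q_0-c)\cap(c-Q_0)$ has volume at least $2^{-d}\vol Q_0\ge2^{-1-L}$.

This set is an intersection of at most $L$ symmetric slabs. If $y\in Q$, then $c+y$ and $c-y$ lie in $P$, and so $y\in P$ by the symmetry and convexity of $P$. Lemma~\ref{lem:random}(b) now gives $2^{-1-L}\le d^{-d/8}$, that is, $L\ge\frac18d\log d-1$.

\paragraph{The quadratic tree.}
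Check that $x\in C$ with the $d$ tests $x_r^2>1$. Split the $g_i$ into $\lceil\mu/b\rceil$ blocks of size at most $b=\lceil d^{1/4}\rceil$. For each block $I$, test whether $\sum_{i\in I}\langle g_i,x\rangle^2>\theta^2$. If not, all the constraints of $I$ hold. If so, check them one by one. By Lemma~\ref{lem:random}(a), the second case occurs for at most $4\mu d^3/\theta^2=4\mu/\sqrt d$ blocks. The depth is at most
\[
d+\lceil\mu/b\rceil+4\mu b/\sqrt d=d+O(d^{3/4}\log^2d).
\]

\paragraph{The randomized linear tree.}
Check that $x\in C$ with $2d$ tests. For each block $I$, draw two independent vectors $\sigma$ of random signs. Call $I$ \emph{suspect} if $|\sum_{i\in I}\sigma_i\langle g_i,x\rangle|>\theta$ for at least one of them. If more than $96\mu/\sqrt d$ blocks are suspect, answer YES. Otherwise check the constraints of the suspect blocks, and answer YES if they all hold.

Points of $P$ are always accepted. A block containing a violated constraint is suspect with probability at least $3/4$. Indeed, once the other signs are fixed, one of the two signs of the violated term makes the sum exceed $\theta$ in absolute value. By Chebyshev's inequality and Lemma~\ref{lem:random}(a), the expected number of suspect blocks is at most $8\mu/\sqrt d$. The error probability is thus at most $1/4+1/12=1/3$, and the depth is $2d+o(d)$. This proves Theorem~\ref{thm:convex}. $\Box$

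\medskip
\noindent{\bf Remark:}
The quadratic tree is asymptotically optimal. Along a complete flag of faces of a convex polytope, $f_i$ is the indicator of the face of codimension $i$. A vertex is therefore a corner of order $d$, and Lemma~\ref{lem:kappa} recovers Rabin's lower bound of $d$ for deterministic trees of any degree.

\paragraph{Concluding remarks and open problems.}
On polyhedral problems with inputs in general position, the depths of linear and bounded-degree trees, with or without random bits, are polynomially related, and the polynomial cannot be linear. We have not determined the best exponent. For deterministic trees it lies between $2$ and $9$, up to logarithmic factors. The proof of (\ref{eq:cost}) makes $\kappa$ point-location queries, each among at most $m^\kappa$ hyperplanes in dimension at most $s\kappa^2$, so any improvement of Theorem~\ref{thm:pl} lowers the upper exponent.

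For convex polytopes with polynomially many facets and polynomially bounded integer coefficients, the trees of Kane, Lovett and Moran~\cite{KLM} have depth $d\log^{O(1)}d$. In this class, the gap between deterministic linear and algebraic trees is thus at most polylogarithmic. We do not know whether a general convex polytope can exhibit a polynomial gap, or whether degree $2$ suffices in Theorem~\ref{thm:quad}.

\end{document}
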